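\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
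\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A stabilization theorem by steady forces\\ for the 3D Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}\
We prove that every smooth steady solution of the 3D Navier--Stokes system in a bounded domain, however unstable, becomes exponentially stable at any prescribed rate after a modification inside an arbitrarily small ball. The modified flow is maintained by a smooth additional force which is supported in that ball and depends neither on time nor on the state. The modification can be taken arbitrarily small in $L^p$ for $p<3$, and we show that this is impossible for $p=3$. A consequence is a Runge-type theorem: every local steady solution on a compact set with connected complement is the restriction of a stable global flow.

\tableofcontents

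\section{Introduction and statement of the main results}

\subsection{Runge-type theorems and the stability of Navier--Stokes flows}

Runge's theorem \cite{Run} approximates a function which is holomorphic near a compact set by rational functions with poles in prescribed places. It was extended to elliptic equations by Lax \cite{Lax} and Malgrange \cite{Mal}, and to parabolic equations in \cite{Jon,EGP}. Higaki and Sueur \cite{HS} treated the 3D unsteady Stokes system and showed that the global approximations must in general be unbounded. A quantitative version is given in \cite{Hig}. From the point of view of control, these results say that a local flow can be produced by sources placed at a distance.

A flow can only be observed if it is stable. This is no issue for the Stokes system, whose perturbations decay whatever the sources are. It is a central issue for the Navier--Stokes system
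\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{array}{ll}
\partial_t u+u\cdot\nabla u-\Delta u+\nabla q=f&\mbox{in}\ \Omega,\\
\nabla\cdot u=0&\mbox{in}\ \Omega,\\
u=g&\mbox{on}\ \partial\Omega.
\end{array}\right.
\end{equation}
Here and below $\Omega\subset\R^3$ is a bounded connected open set with smooth boundary. By a \emph{steady flow} we mean a real divergence-free field $u\in C^\infty(\overline\Omega)^3$, regarded as a time-independent solution of \eqref{NS} for suitable $f$ and $g$. Its linearized operator is
\[
L_uv=\PP\big(\Delta v-\nabla\cdot(u\otimes v+v\otimes u)\big),\qquad
v\in\cD:=H^2(\Omega)^3\cap H^1_0(\Omega)^3\cap L^2_\sigma(\Omega),
\]
where $\PP$ is the Helmholtz projection. For $\sigma>0$ we call $u$ \emph{$\sigma$-stable} if the spectrum of $L_u$ lies in $\{\Re z<-\sigma\}$.

An unstable steady flow can be stabilized by a localized \emph{feedback}, which measures the perturbation and reacts to it; see Barbu and Triggiani \cite{BT}, Fursikov \cite{Fur} and Raymond \cite{Ray}. Much less is known about controls that do not react. For ordinary differential equations, time-periodic vibrations can sometimes replace feedback \cite{Mee}. In fluids, Strykowski and Sreenivasan \cite{SS} observed that a small fixed obstacle suppresses vortex shedding in a limited range of Reynolds numbers. The first-order effect of a small steady force on an eigenvalue was analysed by Marquet, Sipp and Jacquin \cite{MSJ}. We know of no general theorem on stabilization by steady forces.

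There are two obstacles. (I) A steady force acts on the spectrum only by changing the base flow. The resulting perturbation of $L_u$ is local and has a rigid structure, whereas a stabilizing feedback is nonlocal or has memory. (II) A change of the base flow which is strong enough to move distant eigenvalues has a large local Reynolds number, so it may create instabilities of its own.

We overcome both by building the feedback controller out of fluid. A rapidly oscillating steady flow produces a mean stress proportional to the ambient velocity. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. We arrange for this stress to live in a thin layer, to respond to the normal velocity, and to pull along the layer. By reflection symmetry the layer does not feel its own action, so its gain can be large without causing instability. Two such layers facing each other form a cell with exactly one neutral mode. When the cell shrinks to a point, it acts on the surrounding flow as a linear controller with transfer function $c/(z-a)$, where the real numbers $a$ and $c\neq0$ are at our disposal. A variant of Runge's sweeping of poles shows that sums of these functions suffice to stabilize.

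Several ideas are borrowed. The shrinking argument is modelled on the approximation of point interactions by resonant potentials \cite{AGHH}. The homotopy in Lemma \ref{lem.sweep} is of the kind used by Corach and Su\'arez \cite{CS}, and the treatment of real poles there reflects the parity condition of \cite{YBL}. Lowering multiplicities by rank-one feedback is standard in linear control theory. Base states with designed neutral modes were constructed for convection problems by Vakulenko \cite{Vak}.

\subsection{A positive result below the critical exponent}

\begin{theorema}\label{thma}
Let $\bar u$ be a steady flow, with force $\bar f$ and boundary data $g$. Let $\omega\subset\Omega$ be a nonempty open set, and let $\sigma>0$, $2\le p<3$ and $\ep>0$. There is a real divergence-free field $U\in C_c^\infty(\omega)^3$ such that $\bar u+U$ is $\sigma$-stable and
\begin{equation}\label{small}
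\|U\|_{L^p}+\|\nabla U\|_{L^{p/2}}<\ep .
\end{equation}
The flow $\bar u+U$ solves \eqref{NS} with the data $(\bar f+f,g)$, where $f\in C_c^\infty(\omega)^3$ is independent of time. Moreover, there are $C,r_0>0$ with the following property. If $v_0\in H^1_0(\Omega)^3$ is divergence free and $\|v_0\|_{H^1}<r_0$, then the strong solution $u$ with these data and with initial value $\bar u+U+v_0$ is global, and
\begin{equation}\label{decay}
\|u(t)-\bar u-U\|_{H^1}\le Ce^{-\sigma t}\|v_0\|_{H^1},\qquad t\ge0 .
\end{equation}
\end{theorema}

Thus the stable flow is \emph{exactly} the given one outside $\omega$, and $\omega$ may be far from the region that causes the instability. We also obtain a Runge-type statement.

\begin{corollary}\label{cor}
Let $K\subset\Omega$ be compact with $\Omega\setminus K$ connected, and let $v$ be a smooth solution of the unforced steady Navier--Stokes system near $K$. For every $\sigma>0$ there is a $\sigma$-stable steady flow which equals $v$ near $K$, vanishes on $\partial\Omega$, and is driven by a force in $C_c^\infty(\Omega\setminus K)^3$.
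\end{corollary}

Both results are proved in Section \ref{sec.A}.

\begin{remark}
\begin{enumerate}[(i)]
\item
The force is
\begin{equation}\label{force}
f=\nabla\cdot\big(U\otimes U+\bar u\otimes U+U\otimes\bar u-\nabla U-(\nabla U)^\top\big).
\end{equation}
It has zero resultant and zero torque, and it is small in $W^{-1,p/2}$. For $g=0$, every smooth force admits a steady flow by Leray's theorem. Hence the forces which admit an exponentially stable steady flow are dense in $W^{-1,s}(\Omega)^3$ for $1<s<3/2$.
\item
There is no restriction on the size of $\bar u$. By scaling, the theorem holds for every viscosity.
\item
For the Euler equations, a hyperbolic stagnation point causes linear instability whatever the rest of the flow is \cite{FV,LH}. Theorem \ref{thma} shows that no such local criterion exists at positive viscosity.
\end{enumerate}
\end{remark}

\subsection{A negative result at the critical exponent}

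The range of $p$ in Theorem \ref{thma} cannot be enlarged.

\begin{theorema}\label{thmb}
Let $\bar u$ be a steady flow such that $L_{\bar u}$ has an eigenvalue with positive real part. There is $\ep>0$ such that, for every steady flow $u$ with $\|u-\bar u\|_{L^3}<\ep$, the operator $L_u$ also has an eigenvalue with positive real part.
\end{theorema}

Section \ref{sec.prelim} collects facts on $L_u$ and on the Oseen kernel. Section \ref{sec.A} contains the construction, and ends with a discussion of its limits. Section \ref{sec.B} gives the short proof of Theorem \ref{thmb}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Notation}

\begin{itemize}
\item
We fix $\sigma>0$ and set $\Pi=\{z\in\C~|~\Re z\ge-\sigma\}$. Constants hidden in $\lesssim$ and $O(\cdot)$ may depend on $\sigma$ and on objects fixed earlier in the argument.
\item
$B_R$ is the ball of radius $R$ centered at $0$, and $B=B_1$. We write $x=(x',x_3)$, and $e_1,e_2,e_3$ is the canonical basis. The symmetric gradient of $\varphi$ is $\DD\varphi$.
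\item
Perturbations are complex valued. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and ${}^\top$ denotes transposition. Thus $L_u^\top w=\PP(\Delta w+2(\DD w)u)$ on $\cD$.
\item
For a function $T$ on $\{\Re z\ge0\}$ we put $T^\flat(z)=(T(z)-T(0))/z$, extended by continuity to $z=0$.
\item
$\cX$ is the space of those $S\in H^{-2}(\R^3)^3$ which are supported in $\overline B$ and vanish on constant fields.
\end{itemize}

\subsection{The linearized operator}

The operator $L_u$ is a lower-order perturbation of the Stokes operator. It has compact resolvent, and its eigenfunctions are smooth.

\begin{lemma}\label{lem.L}
Let $u$ be a steady flow.
\begin{enumerate}[(1)]
\item
Every eigenvalue $z\in\Pi$ of $L_u$ satisfies $|z|\le16\|u\|_{L^\infty}^2+4\sigma$.
\item
For $z\in\Pi$ with $|z|$ large and $w\in\cD$, we have $\|w\|_{H^2}+|z|\|w\|_{L^2}\lesssim\|(z-L_u)w\|_{L^2}$.
\item
Suppose that $u=0$ in a ball $B'\subset\Omega$. Let $\varphi$ and $\varphi^*$ be eigenfunctions of $L_u$ and $L_u^\top$. Then $\varphi$ and $\DD\varphi^*$ are real analytic in $B'$, and neither vanishes identically there.
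\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $L_uv=zv$ and $\|v\|_{L^2}=1$, then $|z+\|\nabla v\|_{L^2}^2|\le2\|u\|_{L^\infty}\|\nabla v\|_{L^2}$. Taking real parts gives $\|\nabla v\|_{L^2}\le2\|u\|_{L^\infty}+\sqrt\sigma$, and the bound follows.

(2) This is the resolvent estimate for the Stokes operator \cite{Soh}, which absorbs the lower-order terms when $|z|$ is large.

(3) Let $z$ be the eigenvalue. In $B'$ the eigenfunction is annihilated by $\Delta(z-\Delta)$, so it is analytic. If $w$ solves the direct or the transposed eigenvalue equation in $\Omega$, then $W=(w,\nabla\times w)$ satisfies $|\Delta W|\lesssim|W|+|\nabla W|$. By unique continuation \cite{Aro,FL}, $w$ cannot vanish on an open set unless $w=0$. This settles the claim for $\varphi$.

Suppose that $\varphi^*$ equals a rigid motion $w_0$ in $B'$. The equation shows that $zw_0$ is curl free, hence constant. Since $\DD w_0=0$, the field $\varphi^*-w_0$ solves the transposed equation in $\Omega$, with a modified pressure. Therefore $\varphi^*=w_0$ in $\Omega$, and the boundary condition gives $\varphi^*=0$, a contradiction.
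\end{proof}

\subsection{The Oseen kernel}

Let $p_t$ be the heat kernel of $\R^3$. The kernel of $e^{t\Delta}\PP$ in $\R^3$ is
\[
\cO_t=p_t\,\Id+\nabla^2\int_t^\infty p_\tau\dd\tau .
\]
It is even in $x$, and $|\nabla^k\cO_t(x)|\lesssim_k(|x|^2+t)^{-(3+k)/2}$. We set
\[
G_z^\tau S=\int_0^\tau e^{-zt}\,\cO_t*S\dd t\quad(z\in\C,\ \tau<\infty),\qquad
G_z=G_z^\infty\quad(\Re z\ge0).
\]

\begin{lemma}\label{lem.G}
Regard these as operators from $\cX$ to $L^2(B)^3$.
\begin{enumerate}[(1)]
\item
$G_z$ and $G_z^\flat$ are bounded and continuous in norm on $\{\Re z\ge0\}$. Moreover, $\|zG_zS\|_{L^2(B)}\lesssim(1+|z|^{1/2})\|S\|_{H^{-1}}$.
\item
If $\delta\to0$ and $\zeta\to\zeta_*$ with $\Re\zeta\ge-\sigma\delta^2$, then
\[
G_\zeta^{1/\delta^2}=G_0+\zeta\big(G^\flat_{\zeta_*}+o(1)\big)+O(\delta^3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\in\cX$ we have
\begin{equation}\label{Ot}
\|\cO_t*S\|_{L^2(B)}\lesssim\min\{t^{-1},t^{-5/2}\}\|S\|_{H^{-2}} .
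\end{equation}
For $t\le1$ this follows from Plancherel's theorem. For $t\ge1$, replace $\cO_t$ by $\cO_t-\cO_t(0)$ and use that $\cO_t$ is even.

The symbol of $G^1_z$ is $O((1+|z|+|\xi|^2)^{-1})$ for $\Re z\ge0$. The integral over $t\ge1$ is $O((1+|z|)^{-1})$, by \eqref{Ot} and an integration by parts in $t$. This gives the bounds on $G_z$ and $zG_z$.

Finally, $|(e^{-\zeta t}-1)/\zeta|\le e^\sigma t$ whenever $t\Re\zeta\ge-\sigma$, and $t$ times the right side of \eqref{Ot} is integrable. The assertions on $G_z^\flat$, and (2), follow by dominated convergence.
\end{proof}

One component plays a special role. The third component of $\cO_t*(e_1\partial_1\delta_0)$, where $\delta_0$ is the Dirac mass, is
\begin{equation}\label{kt}
k_t=\int_t^\infty\partial_1^2\partial_3p_\tau\dd\tau,\qquad\text{which is odd in $x_3$.}
\end{equation}
For $\Re z\ge0$ let $h_z=\int_0^\infty e^{-zt}k_t\dd t$ and $\mu(z)=8\pi h_z(e_3)$.

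\begin{lemma}\label{lem.h}
Let $\Re z\ge0$.
\begin{enumerate}[(1)]
\item
We have $|h_z^\flat(x)|\lesssim|x_3|/|x|$. The Fourier transform of $h_z$ in $x'$ satisfies $|\hat h_z(\xi',x_3)|\le|\xi'||x_3|e^{-|\xi'||x_3|}$. The gradients of $h_z$ and $h_z^\flat$ are bounded for $|x|\ge1/2$, uniformly in $z$.
\item
We have $\mu(0)=1$ and $\mu^\flat(0)=-1/4$. For every $r>0$, $\sup_{|z|\ge r}|\mu(z)|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Formula \eqref{kt} gives $|k_t(x)|\lesssim|x_3|(|x|^2+t)^{-5/2}$ and $|\nabla k_t(x)|\lesssim(|x|^2+t)^{-5/2}$. These imply the first and the last assertion.

Next, $h_z=\partial_1^2\partial_3(-\Delta)^{-1}(z-\Delta)^{-1}\delta_0$. With $k=|\xi'|$ and $k'=\sqrt{z+k^2}$, this yields
\[
\hat h_z(\xi',x_3)=\operatorname{sgn}(x_3)\,\frac{\xi_1^2}{2z}\big(e^{-k|x_3|}-e^{-k'|x_3|}\big),\qquad z\ne0.
\]
Since $\Re k'\ge k$ and $|k'-k|\le|z|/(2k)$, the bound follows. It extends to $z=0$ by continuity.

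(2) We have $\partial_1^2\partial_3p_\tau(e_3)=p_\tau(e_3)/(4\tau^2)>0$. Hence $k_t(e_3)>0$, and
\[
\int_0^\infty k_t(e_3)\dd t=\int_0^\infty\frac{p_\tau(e_3)}{4\tau}\dd\tau=\frac1{8\pi},\qquad
\int_0^\infty t\,k_t(e_3)\dd t=\int_0^\infty\frac{p_\tau(e_3)}{8}\dd\tau=\frac1{32\pi}.
\]
So $\mu$ is the Laplace transform of a probability density with mean $1/4$. In particular $|\mu(z)|<1$ for $z\ne0$, and $\mu(z)\to0$ as $|z|\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thma}}\label{sec.A}

The proof has six steps. Section \ref{sec.osc} shows that an oscillating flow generates a stress $b\,v_3\,e_1\otimes e_1$, with $b$ arbitrary. In Section \ref{sec.thin} we concentrate $b$ on layers that do not act on themselves. Section \ref{sec.cell} combines two layers into a cell. In Section \ref{sec.ins} we insert small cells into a given flow and compare the spectrum with that of a feedback system. Section \ref{sec.sweep} constructs the feedback, and Section \ref{sec.end} concludes.

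\subsection{The stress generated by an oscillating flow}\label{sec.osc}

For a divergence-free $V\in C_c^\infty(B)^3$ and $z\in\C$, consider smooth solutions of
\begin{equation}\label{loc}
zv-\Delta v+\nabla q=-\nabla\cdot(V\otimes v+v\otimes V),\qquad\nabla\cdot v=0\qquad\text{near }\overline B.
\end{equation}

\begin{lemma}\label{lem.osc}
Let $b,\theta\in C_c^\infty(B)$ be real, with $\theta=1$ on the support of $b$. For small $\lambda>0$ there are a real divergence-free $V\in C_c^\infty(B)^3$ and real linear operators $\cC,\cE:H^2(\R^3)^3\to L^2(B)^3$ with the following properties. The fields $\cC\varphi$ and $\cE\varphi$ depend only on $\DD\varphi|_B$, and
\begin{equation}\label{CE}
\|V\|_{L^\infty}\lesssim\lambda^{-2/3},\qquad
\|\cC\varphi\|_{L^2}\lesssim\lambda^{4/3}\|\varphi\|_{H^1},\qquad
\|\cE\varphi\|_{L^2}\lesssim\lambda^{1/3}\|\varphi\|_{H^2}.
\end{equation}
Every solution of \eqref{loc} satisfies
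\begin{equation}\label{eff}
-\nabla\cdot(V\otimes v+v\otimes V)=\partial_1(bv_3)\,e_1+(\cE-z\cC)^\top v .
\end{equation}
For fixed $\theta$, the field $V$ is affine in $b$, and $\cC,\cE$ are polynomials of degree at most $4$ in $b$. The bounds \eqref{CE} are uniform when $b$ ranges over a bounded subset of a finite-dimensional space.
\end{lemma}

\begin{proof}
Let $y\in(\R/2\pi\mathbb Z)^3$, let $M_y$ be the mean in $y$, and let $\Lambda=(-\Delta_y)^{-1}\PP_y$ on fields with zero mean. If $W(x,y)$ is a trigonometric polynomial in $y$ with $M_yW=0$ and $\nabla_y\cdot W=0$, we define the divergence-free field
\[
W^\lambda(x)=\lambda\nabla\times\big[(\nabla_y\times\Lambda W)(x,x/\lambda)\big]
=\big(W+\lambda\nabla_x\times\nabla_y\times\Lambda W\big)(x,x/\lambda).
\]
We take $V=\lambda^{-2/3}V_0^\lambda$, where
\[
V_0=\alpha e_3+\beta e_1,\qquad\alpha=16\,b(x)\cos2y_2,\qquad\beta=\theta(x)\cos y_2\cos y_3 .
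\]

\emph{Three profiles.} For a symmetric matrix $E$ put
\[
F_1=2EV_0,\qquad F_2=2\DD_y(\Lambda F_1)V_0,\qquad F_3=2\DD_y(\Lambda F_2)V_0+bE_{11}e_3 .
\]
We claim that all three have zero mean. This is clear for $F_1$. It holds for $F_2$ because $V_0$ and $\Lambda F_1$ are even in $y$, so that $F_2$ is odd.

For $F_3$, let $a$ be a constant vector and set
\[
W=\Lambda(a\cdot\nabla_y)V_0=\tfrac14(a\cdot\nabla_y\alpha)e_3+\tfrac12(a\cdot\nabla_y\beta)e_1 .
\]
Integrating by parts in $y$, we get
\[
a\cdot M_y\big(2\DD_y(\Lambda F_2)V_0\big)=-M_y\big(\Lambda F_2\cdot(a\cdot\nabla_y)V_0\big)
=-2M_y\big(\DD_y(\Lambda F_1):V_0\otimes W\big).
\]
Here $\Lambda F_1=\frac12\PP_y(\alpha Ee_3)+\PP_y(\beta Ee_1)$. A triple product has nonzero mean only if one factor has the frequencies of $\alpha$ and two have those of $\beta$. If the first factor is the one with the frequencies of $\alpha$, the term contains the $(1,1)$ entry of $\DD_y(\Lambda F_1)$. This entry vanishes because nothing depends on $y_1$. In the other cases the term contains the $(1,3)$ entry of $\DD_y\PP_y(\beta Ee_1)$, which is $\frac12E_{11}\partial_{y_3}\beta$. The expression therefore equals
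\begin{align*}
-E_{11}M_y\Big(\partial_{y_3}\beta\,\big(\tfrac14\beta\,a\cdot\nabla_y\alpha+\tfrac12\alpha\,a\cdot\nabla_y\beta\big)\Big)
&=-\tfrac12E_{11}a_3\,M_y\big(\alpha(\partial_{y_3}\beta)^2\big)\\
&=-b\,\theta^2E_{11}a_3 .
\end{align*}
Since $b\theta^2=b$, the claim follows.

\emph{The corrector.} Now let $E=E(x)$ be the mollification of $\DD\varphi$ at scale $\lambda$. Then
\[
\|E-\DD\varphi\|_{L^2}\lesssim\lambda\|\varphi\|_{H^2},\qquad
\lambda^k\|\nabla^kE\|_{L^2}\lesssim_k\min\{\|\varphi\|_{H^1},\lambda\|\varphi\|_{H^2}\}\quad(k\ge1).
\]
Below, $O(\lambda^s)$ denotes a field supported in $B$ whose $L^2$ norm is $\lesssim\lambda^s\|\varphi\|_{H^2}$. Profiles are evaluated at $y=x/\lambda$.

Write $F_i=-\Delta_y\Lambda F_i+\nabla_yq_i$ and put $C_i=\lambda^2(\Lambda F_i)^\lambda$. The bounds on $E$ give $\|C_i\|_{L^2}\lesssim\lambda^2\|\varphi\|_{H^1}$ and
\[
\DD C_i=\lambda\DD_y(\Lambda F_i)+O(\lambda^2),\qquad
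\Delta C_i=-F_i+\nabla(\lambda q_i)+O(\lambda).
\]
Define $\cC\varphi=\lambda^{-2/3}C_1+\lambda^{-1/3}C_2+C_3$. This field is smooth, divergence free and compactly supported in $B$. We have
\begin{align*}
2(\DD\varphi)V&=\lambda^{-2/3}F_1+O(\lambda^{1/3}),&
2\lambda^{-2/3}(\DD C_1)V&=\lambda^{-1/3}F_2+O(\lambda^{2/3}),\\
2\lambda^{-1/3}(\DD C_2)V&=F_3-bE_{11}e_3+O(\lambda),&
2(\DD C_3)V&=O(\lambda^{1/3}).
\end{align*}
Adding $\Delta\cC\varphi$ cancels the terms $F_i$. We obtain an explicit $\pi\in C_c^\infty(B)$ such that
\begin{equation}\label{corr}
\Delta\cC\varphi+2\DD(\varphi+\cC\varphi)V=-b\,\partial_1\varphi_1\,e_3+\nabla\pi+\cE\varphi,\qquad\cE\varphi=O(\lambda^{1/3}).
\end{equation}
This defines $\cE$ and proves \eqref{CE}. The dependence on $b$ is visible in the formulas.

\emph{The identity.} Testing \eqref{loc} with $\cC\varphi$ gives $\langle v,\Delta\cC\varphi+2\DD(\cC\varphi)V-z\cC\varphi\rangle=0$. Together with \eqref{corr}, this yields
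\[
\langle v,2(\DD\varphi)V\rangle=\langle v,-b\,\partial_1\varphi_1\,e_3+\cE\varphi-z\cC\varphi\rangle
\]
for every $\varphi$, which is \eqref{eff}.
\end{proof}

\subsection{Layers without self-interaction}\label{sec.thin}

By \eqref{kt}, a stress $e_1\otimes e_1$ carried by a horizontal plane creates no vertical velocity on that plane. A layer of definite thickness loses this property at wavelengths comparable to the thickness. We therefore spread the layer over many scales.

\begin{lemma}\label{lem.thin}
For every $\eta>0$ there is a smooth probability density $\rho$, supported in $B_\eta$, such that the operator $H_zw=h_z*(\rho w)$ on $L^2(\rho\dd x)$ satisfies
\[
\|H_z\|+\|H_z^\flat\|\le\eta\qquad\text{for }\Re z\ge0 .
\]
\end{lemma}

\begin{proof}
Fix smooth probability densities $\rho'$ on $\R^2$, supported in $\{|x'|<\eta/2\}$, and $\vartheta$ on $\R$, supported in $(1,2)$. For a large integer $M$ put
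\[
\rho(x)=\rho'(x')\varrho(x_3),\qquad\varrho(t)=\frac1M\sum_{j=M+1}^{2M}4^j\vartheta(4^jt).
\]
We take the Fourier transform in $x'$ and estimate the resulting integral operator in $x_3$ by its Hilbert--Schmidt norm. Lemma \ref{lem.h} (1) gives
\[
\|H_z\|^2\le\|\rho'\|_{L^\infty}^2\,\sup_{k>0}\iint\big(k|t-t'|e^{-k|t-t'|}\big)^2\varrho(t)\varrho(t')\dd t\dd t' .
\]
Expand both sums, with indices $j$ and $j'$. The terms with $j=j'$ contribute at most $1/M$. If $j<j'$, then $|t-t'|$ lies between $4^{-j}/2$ and $2\cdot4^{-j}$. Since $\sum_{j\in\mathbb Z}(k4^{-j})^2e^{-k4^{-j}}$ is bounded uniformly in $k$, the terms with $j\ne j'$ contribute $O(1/M)$. Thus $\|H_z\|\lesssim M^{-1/2}$.

On the support of $\rho\otimes\rho$, the kernel of $H_z^\flat$ is $O(\min\{1,4^{-M}/|x'-y'|\})$. Its Hilbert--Schmidt norm therefore tends to zero as $M\to\infty$, uniformly in $z$.
\end{proof}

\subsection{A cell with one neutral mode}\label{sec.cell}

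In the next lemma, $\cI$ records what the cell measures, $\cS$ gives the force it exerts, and $\gamma$ is a tuning parameter.

\begin{lemma}\label{lem.cell}
Let $c\in\R\setminus\{0\}$ and $\eta>0$. For every sufficiently large $Z$ there are
\begin{itemize}
\item a number $\gamma_*\in\R$ and real divergence-free fields $V_\gamma\in C_c^\infty(B)^3$, affine in $\gamma\in\R$, with $25\|V_{\gamma_*}\|_{L^\infty}^2\le Z$,
\item a Hilbert space $\cH$ and bounded operators $\cI:L^2(B)^3\to\cH$ and $\cS(z,\gamma):\cH\to\cX$, the latter polynomial in $(z,\gamma)$,
\end{itemize}
such that the following hold, with $T(z,\gamma)=\Id-\cI G_z\cS(z,\gamma)$.
\begin{enumerate}[(1)]
\item
If $v$ solves \eqref{loc} with $V=V_\gamma$, the right side of \eqref{loc} equals $\cS(z,\gamma)\cI v$.
\item
$T(z,\gamma_*)$ is invertible for $\Re z\ge0$ and $0<|z|\le Z$.
\item
The kernel of $T(0,\gamma_*)$ is spanned by one vector $X^*$, and its range is the kernel of a continuous linear form $\ell$. Moreover,
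\[
\ell\big(T^\flat(0,\gamma_*)X^*\big)=1,\qquad
\kappa:=-\ell\big(\partial_\gamma T(0,\gamma_*)X^*\big)\in\R\setminus\{0\}.
\]
\item
Define a matrix $E$ by $\langle\cS(0,\gamma_*)X^*,\varphi\rangle=-E:\nabla\varphi$ for affine $\varphi$. Define a vector $n$ by $\ell(\cI a)=n\cdot a$ for constant fields $a$. Then
\[
|E-e_1\otimes e_1|+|n-ce_3|<\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r>0$ with $16\pi(1/r-r)=c$; then $r\ne1$. Let $\rho$ be given by Lemma \ref{lem.thin} with a small parameter $\eta'$, and put
\[
\rho_\pm=\rho(\cdot\mp e_3/2),\qquad g_+=-8\pi r\gamma,\qquad g_-=8\pi/r,\qquad b=g_+\rho_++g_-\rho_- .
\]
Fix $\theta\in C_c^\infty(B)$ equal to $1$ on the supports of $\rho_\pm$. Lemma \ref{lem.osc} with $\lambda=Z^{-1/2}$ provides $V_\gamma$, $\cC$ and $\cE$. For $|\gamma-1|\le1$ we have $\|V_\gamma\|^2_{L^\infty}\lesssim Z^{2/3}$, which gives the required bound when $Z$ is large. Define
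\begin{gather*}
\cH=L^2(\rho_+\dd x)\oplus L^2(\rho_-\dd x)\oplus L^2(B)^3,\qquad
\cI v=(v_3,v_3,\lambda^{1/6}v),\\
\cS(z,\gamma)(X_+,X_-,X_0)=\partial_1(g_+\rho_+X_++g_-\rho_-X_-)\,e_1+\lambda^{-1/6}(\cE-z\cC)^\top X_0 .
\end{gather*}
Then (1) is \eqref{eff}.

\emph{Comparison with a matrix.} Identify $\C^2$ with the subspace of $\cH$ on which $X_\pm$ are constant and $X_0=0$. Let $T_0(z,\gamma)$ be the identity on its orthogonal complement, and on $\C^2$ let
\[
T_0(z,\gamma)=\begin{pmatrix}1&-\mu(z)/r\\-r\gamma\mu(z)&1\end{pmatrix}.
\]
We claim that, uniformly for $\Re z\ge0$, $|z|\le Z$ and $|\gamma-1|\le1$,
\begin{equation}\label{TT0}
\|T-T_0\|+\|T^\flat-T_0^\flat\|+\|\partial_\gamma T-\partial_\gamma T_0\|\le C\eta'+C_{\eta'}\lambda^{1/6}.
\end{equation}
To see this, consider the blocks of $\cI G_z\cS$.
\begin{itemize}
\item
The action of each layer on itself is $O(\eta')$, by Lemma \ref{lem.thin}.
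\item
Between the two layers, the kernel $h_z(x-y)$ equals $\pm\mu(z)/(8\pi)+O(\eta')$, and the same holds for $h_z^\flat$ and $\mu^\flat$, by Lemma \ref{lem.h}. The constant parts give the off-diagonal entries of $T_0$.
\item
The blocks involving the third summand of $\cH$ are bounded by $C_{\eta'}\lambda^{1/6}$. This follows from Lemma \ref{lem.G} (1), from \eqref{CE} and from $|z|^{1/2}\lambda^{4/3}\le\lambda^{1/3}$.
\end{itemize}
Derivatives in $\gamma$ obey the same bounds, since all blocks are polynomials in $\gamma$ of bounded degree. This proves \eqref{TT0}. We choose first $\eta'$ small and then $Z$ large.

\emph{The matrix.} Its determinant is $1-\gamma\mu(z)^2$. For $\gamma=1$ this is bounded away from zero outside any neighborhood of $z=0$, by Lemma \ref{lem.h} (2). At $(z,\gamma)=(0,1)$, the kernel and the cokernel are given by
\[
X^\circ=\frac{1}{8\pi(1-r)}(1,r)^\top,\qquad\ell^\circ=\frac{16\pi(1-r)}{r}(r,1).
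\]
Using $\mu^\flat(0)=-1/4$, we compute at this point
\begin{equation}\label{values}
\ell^\circ T_0^\flat X^\circ=1,\quad
\ell^\circ\partial_\gamma T_0X^\circ=-2,\quad
g_+X^\circ_++g_-X^\circ_-=1,\quad
\ell^\circ(1,1)^\top=c .
\end{equation}

\emph{Perturbation.} Split the source space as $\C X^\circ\oplus(X^\circ)^\perp$, and split the target space into the range of $T_0(0,1)$ and its orthogonal line. In a fixed neighborhood of $(0,1)$, the block of $T$ from $(X^\circ)^\perp$ to that range is invertible. So $T$ is invertible there if and only if its scalar Schur complement $F(z,\gamma)$ is nonzero.

By \eqref{TT0}, the functions $F$, $F^\flat$ and $\partial_\gamma F$ are uniformly close to those associated with $T_0$. By \eqref{values}, after shrinking the fixed neighborhood, $F^\flat$ and $\partial_\gamma F$ are bounded away from zero in it. Since $F(0,\gamma)$ is real, it vanishes at some $\gamma_*$ close to $1$. Then $F(z,\gamma_*)=zF^\flat(z,\gamma_*)\neq0$ for $z\neq0$ in the neighborhood. For the remaining $z$, the operator $T(z,\gamma_*)$ is a small perturbation of $T_0(z,1)$, whose inverse is uniformly bounded. This proves (2).

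The Schur reduction also shows that $T(0,\gamma_*)$ has a one-dimensional kernel and cokernel. They are given by real $X^*$ and $\ell$ close to $X^\circ$ and $\ell^\circ$. After normalizing $\ell$, (3) follows from \eqref{values}, with $\kappa$ close to $2$.

Finally, up to errors bounded by $C_{\eta'}\lambda^{1/6}$, we have
\[
E=\Big(g_+\int\rho_+X^*_++g_-\int\rho_-X_-^*\Big)e_1\otimes e_1,\qquad\cI a=(a_3,a_3,0).
\]
The last two identities in \eqref{values} now give (4).
\end{proof}

\subsection{Insertion of small cells}\label{sec.ins}

In this subsection $u$ is a steady flow which vanishes in $B_{3R}\subset\Omega$. We first separate the local response to a force from the response of the rest of the domain.

Fix $\chi\in C_c^\infty(B_{3R})$ equal to $1$ on $B_{2R}$. Let $\psi_0=1/(4\pi|x|)$ and $\psi_t=\psi_0*p_t$, so that $\cO_t*S=\nabla\times\nabla\times(\psi_t*S)$. For a distribution $S$ supported in $B_R$, put
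\[
\Phi=\int_0^1e^{-zt}\,\nabla\times(\psi_t*S)\dd t,\qquad v^S=\nabla\times(\chi\Phi).
\]
The field $v^S$ is divergence free, is supported in $B_{3R}$, and equals $G_z^1S$ in $B_{2R}$. From $(z-\Delta)\Phi=\nabla\times(\psi_0*S-e^{-z}\psi_1*S)$ we obtain
\begin{equation}\label{param}
(z-\Delta)v^S=S-\cR_zS+\nabla\big(\chi\nabla\cdot(\psi_0*S)\big),
\end{equation}
where
\begin{align*}
\cR_zS={}&e^{-z}\nabla\times\big(\chi\nabla\times(\psi_1*S)\big)+\nabla\times([\Delta,\chi]\Phi)\\
&+\big(\nabla\cdot(\psi_0*S)\big)\nabla\chi-\nabla\chi\times\big(\nabla\times(\psi_0*S)\big).
\end{align*}
The operator $\cR_z$ is entire in $z$. Its kernel is smooth, with derivatives bounded uniformly for $z\in\Pi$. Hence
\begin{equation}\label{Rz}
\|\cR_zS\|_{L^2}\lesssim\|S\|_*:=\sup\{|\langle S,\varphi\rangle|~|~\|\varphi\|_{C^2(\R^3)}\le1\},\qquad z\in\Pi .
\end{equation}

Let $\Sigma=e_1\partial_1\delta_0$. Given $a_1,\dots,a_J\in\R$ and $c_1,\dots,c_J\in\R\setminus\{0\}$, consider the following system for $(w,\xi)\in\cD\times\C^J$:
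\begin{equation}\label{model}
(z-L_u)w=\Big(\sum_{k=1}^J\xi_k\Big)\PP\cR_z\Sigma,\qquad(z-a_j)\xi_j=c_jw_3(0)\quad(1\le j\le J).
\end{equation}
It is the eigenvalue problem of a feedback system with transfer function $\sum_jc_j/(z-a_j)$. The next result says that a steady flow can play the role of this feedback.

\begin{proposition}\label{prop.ins}
Let $m\ge0$. Assume that for every $z\in\Pi$ the solutions of \eqref{model} form a space of dimension at most $m$. Then, for $2\le p<3$ and $\ep>0$, there is a real divergence-free $U\in C_c^\infty(B_R)^3$ which satisfies \eqref{small}, vanishes on some ball contained in $B_R$, and is such that
\[
\dim\ker(z-L_{u+U})\le m\qquad\text{for all }z\in\Pi .
\]
\end{proposition}

\begin{proof}
We use two compactness arguments. In both, we rely on the following consequence of Lemma \ref{lem.L} (2) and elliptic regularity. If $z\in\Pi$, $w\in\cD$, and both $w$ and $(z-L_u)w$ are bounded in $L^2$, then
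\begin{equation}\label{wbound}
\|w\|_{H^2}+|z|\|w\|_{L^2}\lesssim1 .
\end{equation}
In particular, such $w$ form a relatively compact subset of $C(\overline\Omega)^3$.

\emph{Step 1: separating the points.} Given distinct points $y_j\in B_{R/2}$, matrices $E_j$ and vectors $n_j$, define $\Sigma_j$ by $\langle\Sigma_j,\varphi\rangle=-E_j:\nabla\varphi(y_j)$. Consider
\begin{equation}\label{model2}
(z-L_u)w=\sum_k\xi_k\,\PP\cR_z\Sigma_k,\qquad
(z-a_j)\xi_j=n_j\cdot\Big(w+\sum_{k\ne j}\xi_kG_z^1\Sigma_k\Big)(y_j).
\end{equation}
We claim that there are points $y_j$ and $\eta>0$ with the following property: whenever $|E_j-e_1\otimes e_1|+|n_j-c_je_3|<\eta$ for all $j$, the solution space of \eqref{model2} has dimension at most $m$ for every $z\in\Pi$.

Take a sequence of configurations of distinct points in the plane $\{x_3=0\}$, all tending to $0$. Let $\eta\to0$ so fast that $\eta|y_j-y_k|^{-2}\to0$ for $j\neq k$. If the claim fails, we find along this sequence data $E_j,n_j$, a number $z\in\Pi$, and $m+1$ solutions which are orthonormal in $L^2\times\C^J$.

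For $E_k=e_1\otimes e_1$ and $n_j=c_je_3$, the coefficient $n_j\cdot G_z^1\Sigma_k(y_j)$ vanishes by \eqref{kt}. For the actual data it is therefore $O(\eta|y_j-y_k|^{-2})$, uniformly in $z\in\Pi$. Also $\|\Sigma_k-\Sigma\|_*\to0$, and \eqref{wbound} holds by \eqref{Rz}.

If $|z|\to\infty$ along a subsequence, then $w\to0$ in $L^2$, and the second equation gives $\xi\to0$. This contradicts the normalization. So $z$ is bounded, and a subsequence converges to $m+1$ orthonormal solutions of \eqref{model}. This contradicts the hypothesis and proves the claim.

\emph{Step 2: the flow.} Fix these $y_j$ and $\eta$. Apply Lemma \ref{lem.cell} to each $c_j$, with this $\eta$ and one common $Z$. We mark the resulting objects by the index $j$. For small $\delta>0$ set
\[
U=\sum_jU_j,\qquad U_j(x)=\delta^{-1}V_{j,\gamma_j}\Big(\frac{x-y_j}\delta\Big),\qquad
\gamma_j=\gamma_{j,*}+\frac{\delta^2a_j}{\kappa_j}.
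\]
The supports are disjoint, and
\[
\|U\|_{L^p}+\|\nabla U\|_{L^{p/2}}\lesssim\delta^{3/p-1}\to0 .
\]
It remains to prove the bound on the eigenspaces for small $\delta$. Suppose that along a sequence $\delta\to0$ there is $z\in\Pi$ with $\dim\ker(z-L_{u+U})\ge m+1$. Put $\zeta=\delta^2z$. Lemma \ref{lem.L} (1) gives $|\zeta|\le Z$ for small $\delta$. So we may assume that $\zeta\to\zeta_*$, with $\Re\zeta_*\ge0$ and $|\zeta_*|\le Z$.

\emph{Step 3: the equations for an eigenfunction.} Let $v\in\ker(z-L_{u+U})$ and define
\[
S_j=-\nabla\cdot(U_j\otimes v+v\otimes U_j),\qquad
X_j=\delta^2\,\cI_j\big[v(y_j+\delta\,\cdot)\big],\qquad
w=v-\sum_jv^{S_j}.
\]
The field $v(y_j+\delta\,\cdot)$ solves \eqref{loc} with $V_{j,\gamma_j}$ and $\zeta$. Lemma \ref{lem.cell} (1) therefore gives
\begin{equation}\label{Sj}
S_j=\delta^{-4}\big(\cS_j(\zeta,\gamma_j)X_j\big)\Big(\frac{\cdot-y_j}\delta\Big),\qquad
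\langle S_j,\varphi\rangle=\delta^{-1}\big\langle\cS_j(\zeta,\gamma_j)X_j,\varphi(y_j+\delta\,\cdot)\big\rangle .
\end{equation}
Elements of $\cX$ vanish on constants, so $\|S_j\|_*\lesssim\|X_j\|$. By \eqref{param}, and since $u=0$ on the support of $v^{S_j}$, we have $w\in\cD$ and
\begin{equation}\label{eqw}
(z-L_u)w=\sum_k\PP\cR_zS_k .
\end{equation}
Near $y_j$ we have $v=G_z^1S_j+W_j$, where $W_j=w+\sum_{k\ne j}G_z^1S_k$. Rescaling this identity and applying $\cI_j$, we get
\begin{equation}\label{eqX}
T_j^\delta X_j=\delta^2\,\cI_j\big[W_j(y_j+\delta\,\cdot)\big],\qquad
T_j^\delta:=\Id-\cI_jG_\zeta^{1/\delta^2}\cS_j(\zeta,\gamma_j).
\end{equation}

The linear map $v\mapsto(w,X_1,\dots,X_J)$ is injective, because $v=w$ when all $X_j$ vanish. Choose $m+1$ eigenfunctions whose images are orthonormal in $L^2\times\prod_j\cH_j$. For each of them \eqref{wbound} holds. Hence the fields $W_j$ are bounded and equicontinuous on a fixed neighborhood of $y_j$, and the right side of \eqref{eqX} is $O(\delta^2)$.

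\emph{Step 4: the limit.} Suppose first that $\zeta_*\ne0$. By Lemma \ref{lem.G} (2), $T_j^\delta$ converges to the invertible operator $T_j(\zeta_*,\gamma_{j,*})$. Thus $X_j\to0$. Since $|z|\to\infty$, also $w\to0$ in $L^2$. This contradicts the normalization.

Hence $\zeta_*=0$. Lemma \ref{lem.G} (2) then gives
\[
T_j^\delta=T_j+\zeta T_j^\flat+\frac{\delta^2a_j}{\kappa_j}\partial_\gamma T_j+o(|\zeta|+\delta^2),
\]
where the operators on the right are evaluated at $(0,\gamma_{j,*})$. In particular $T_jX_j\to0$. By Lemma \ref{lem.cell} (3), $X_j=\xi_jX_j^*+o(1)$ for some bounded $\xi_j\in\C$. Applying $\ell_j$ to \eqref{eqX} and dividing by $\delta^2$, we find
\begin{equation}\label{eqxi}
(z-a_j)\xi_j=n_j\cdot W_j(y_j)+o(1+|z|).
\end{equation}
If $|z|\to\infty$ along a subsequence, then $\xi_j\to0$ and $w\to0$ in $L^2$, which is again a contradiction. So we may assume that $z$ and $\xi_j$ converge and that $w$ converges uniformly.

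By \eqref{Sj} and Taylor's formula, $\|S_k-\xi_k\Sigma_k\|_*\to0$. We pass to the limit in \eqref{eqw} and \eqref{eqxi}, and obtain solutions of \eqref{model2}. Since $(w,X_1,\dots,X_J)$ converges strongly, the $m+1$ limits are linearly independent. This contradicts Step 1.
\end{proof}

\subsection{Sweeping of poles}\label{sec.sweep}

The next lemma provides a stabilizing transfer function whose poles are all real.

\begin{lemma}\label{lem.sweep}
Let $P$ be meromorphic in $\C$, with $P(\bar z)=\overline{P(z)}$. Assume that $P(z)\to0$ as $z\to\infty$ in $\Pi$ and that $P$ has a pole in $\Pi$. Then there is a function
\[
K(z)=\sum_{j=1}^J\frac{c_j}{z-a_j},
\]
with distinct real $a_j$ and nonzero real $c_j$, such that the following hold for $z\in\Pi$.
\begin{enumerate}[(1)]
\item If $z$ is a pole of $P$, then $K(z)$ is finite and nonzero.
\item If $z=a_j$ for some $j$, then $P(z)$ is finite and nonzero.
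\item In all other cases, $K(z)P(z)\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA$ be the real Banach algebra of functions $F$ which are continuous on $\Pi\cup\{\infty\}$, holomorphic in the interior of $\Pi$, and satisfy $F(\bar z)=\overline{F(z)}$. Put $s=\sigma+1$. The map $z\mapsto1/(z+s)$ sends $\Pi\cup\{\infty\}$ onto a closed disc. Hence real polynomials in $1/(z+s)$ are dense in $\cA$.

Let $z_1,\dots,z_k$ be the poles of $P$ in $\Pi$, repeated according to their order, and set
\[
D=\prod_{i=1}^k\frac{z-z_i}{z+s},\qquad N=\frac{DP}{z+s}\in\cA .
\]
The function $N$ is holomorphic near $\Pi$ and does not vanish at the $z_i$. Its zeros in $\Pi$ are isolated.

For each index $i$ with $z_i$ real, choose $a_i>z_i$ so close to $z_i$ that $N\neq0$ on $[z_i,a_i]$. We take these $a_i$ distinct from each other and from the poles of $P$. Let $D_1=\prod_i(z-a_i)/(z+s)$, where the product runs over these indices.

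We now move the roots of the numerator of $DD_1$. First slide each $a_i$ to $z_i$. All roots then come in conjugate pairs, counting a double real root as a pair. Next move each pair out of $\Pi$ along conjugate paths which avoid the zeros of $N$. This gives a continuous path $(F_t)_{0\le t\le1}$ of rational functions in $\cA$. We have $F_0=DD_1$ and $F_t(\infty)=1$. Moreover, $F_t$ and $N$ have no common zero in $\Pi$, and $F_1$ is invertible in $\cA$.

Write $F\sim F'$ if $F'\in F\cA^\times+N\cA$, where $\cA^\times$ is the group of invertible elements. This is an equivalence relation. Fix $t$. By interpolation at the zeros of $F_t$, there is a real polynomial $g$ in $1/(z+s)$ such that $\phi=(1-gN)/F_t$ belongs to $\cA$. Then
\[
F_{t'}=F_t\big(1+\phi\,(F_{t'}-F_t)\big)+gN(F_{t'}-F_t),
\]
so $F_{t'}\sim F_t$ for $t'$ close to $t$. By connectedness, $F_0\sim F_1$. Hence there is $g_0\in\cA$ such that $DD_1-g_0N$ is invertible. With $K_0=g_0/((z+s)D_1)$, this reads
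\begin{equation}\label{unit}
DD_1(1-K_0P)=DD_1-(D_1K_0)(DP)\in\cA^\times .
\end{equation}

The function $K_0$ is the sum of its simple principal parts at the $a_i$ and of an element of $\cA$ vanishing at $\infty$. This element is a uniform limit on $\Pi$ of real linear combinations of the functions $1/(z-a)$ with $a<-\sigma$. Indeed, differentiation in $a$ shows that their closed span contains $(z+s)^{-l}$ for all $l\ge1$. We replace the element by a close approximation of this form, and call the resulting function $K$. Since $D_1$ and $DP$ are bounded on $\Pi$, \eqref{unit} remains true with $K$ in place of $K_0$. Evaluating it at the zeros of $D$, at the zeros of $D_1$, and at the other points of $\Pi$ gives (1), (2) and (3).
\end{proof}

\subsection{End of the proof}\label{sec.end}

For a steady flow $u$, let
\[
m(u)=\max_{z\in\Pi}\dim\ker(z-L_u).
\]
This number is finite, and $u$ is $\sigma$-stable if and only if $m(u)=0$.

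\begin{lemma}\label{lem.ind}
Suppose that $u$ vanishes in a ball $B'\subset\omega$ and that $m(u)\ge1$. For every $\ep>0$ there is a real divergence-free $U\in C_c^\infty(B')^3$ satisfying \eqref{small} such that $m(u+U)\le m(u)-1$ and $u+U$ vanishes in some ball contained in $B'$.
\end{lemma}

\begin{proof}
For each of the finitely many eigenvalues $z\in\Pi$ of $L_u$, choose eigenfunctions $\varphi$ of $L_u$ and $\varphi^*$ of $L_u^\top$. By Lemma \ref{lem.L} (3), the functions
\[
(y,Q)\mapsto Qe_3\cdot\varphi(y),\qquad(y,Q)\mapsto Qe_1\cdot\DD\varphi^*(y)Qe_1
\]
are analytic and not identically zero on the connected manifold $B'\times SO(3)$. So there is a point at which none of them vanishes. After a rigid change of coordinates, we may assume that $B_{3R}\subset B'$ and that, for all these eigenvalues,
\begin{equation}\label{generic}
\varphi_3(0)\ne0,\qquad\partial_1\varphi_1^*(0)\ne0 .
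\end{equation}
In $B'$ the field $(z-\Delta)\varphi^*$ is a gradient. Pairing \eqref{param} with $\varphi^*$, for $S=\Sigma$, we thus get
\begin{equation}\label{pair}
\langle\PP\cR_z\Sigma,\varphi^*\rangle=\langle\Sigma,\varphi^*\rangle=-\partial_1\varphi_1^*(0)\neq0 .
\end{equation}
Consequently, when $z\in\Pi$ is an eigenvalue, every solution of \eqref{model} satisfies
\begin{equation}\label{forced}
\textstyle\sum_k\xi_k=0,\qquad w\in\ker(z-L_u).
\end{equation}
By Proposition \ref{prop.ins}, it suffices to choose $a_j$ and $c_j$ so that the solution spaces of \eqref{model} have dimension at most $m(u)-1$.

\emph{The case $m(u)\ge2$.} Take $J=1$, $a_1=0$ and $c_1=1$. If $z$ is not an eigenvalue, then $w$ is determined by $\xi_1$, and the dimension is at most $1$. If $z$ is an eigenvalue, then \eqref{forced} gives $\xi_1=0$ and $w\in\ker(z-L_u)$, and the second equation gives $w_3(0)=0$. By \eqref{generic}, the dimension is at most $m(u)-1$.

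\emph{The case $m(u)=1$.} Define
\[
P(z)=e_3\cdot\big[(z-L_u)^{-1}\PP\cR_z\Sigma\big](0).
\]
This function is meromorphic, and $P(\bar z)=\overline{P(z)}$. It tends to $0$ at infinity in $\Pi$, by \eqref{Rz}, Lemma \ref{lem.L} (2) and the inequality $\|w\|_{L^\infty}\lesssim\|w\|_{L^2}^{1/4}\|w\|_{H^2}^{3/4}$.

At an eigenvalue $z\in\Pi$, the leading Laurent coefficient of the resolvent maps into $\ker(z-L_u)$ and vanishes on the range of $z-L_u$. It is therefore a nonzero multiple of $\langle\cdot,\varphi^*\rangle\varphi$. By \eqref{generic} and \eqref{pair}, the poles of $P$ in $\Pi$ are exactly the eigenvalues of $L_u$ in $\Pi$.

Take $a_j$ and $c_j$ from Lemma \ref{lem.sweep}. Let $(w,\xi)$ solve \eqref{model} with $z\in\Pi$, and put $\xi_0=\sum_k\xi_k$. There are three possibilities.
\begin{itemize}
\item
If $z$ is an eigenvalue, then $z\ne a_j$ for all $j$, and \eqref{forced} gives $0=\xi_0=K(z)w_3(0)$. So $w_3(0)=0$ and $\xi=0$. Since $w$ is a multiple of $\varphi$, \eqref{generic} gives $w=0$.
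\item
If $z=a_j$, then $0=w_3(0)=P(z)\xi_0$. So $\xi_0=0$ and $w=0$. The equations give $\xi_k=0$ for $k\ne j$, and then $\xi_j=0$.
\item
Otherwise $\xi_0=K(z)P(z)\xi_0$. So $\xi_0=0$, $w=0$ and $\xi=0$.
\end{itemize}
Thus \eqref{model} has only the zero solution for every $z\in\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}]
Near a point $x_0\in\omega$, write $\bar u=\nabla\times A$ with $A$ smooth and $A(x_0)=0$. Let $\chi_0\in C_c^\infty(B)$ equal $1$ near $0$, and set
\[
U_0=-\nabla\times\big(\chi_0((\cdot-x_0)/r)A\big).
\]
We have $|U_0|+r|\nabla U_0|\lesssim1$, and $U_0$ is supported in a ball of radius $r$. For small $r$, it satisfies \eqref{small} with $\ep/2$ in place of $\ep$. The flow $\bar u+U_0$ vanishes near $x_0$.

Let $m_0=m(\bar u+U_0)$. We apply Lemma \ref{lem.ind} at most $m_0$ times, each time with $\ep/(2m_0+2)$ in place of $\ep$. Let $U$ be the sum of $U_0$ and of the resulting fields. Then \eqref{small} holds and $m(\bar u+U)=0$. The flow $\bar u+U$ solves \eqref{NS} with the additional force \eqref{force} and with unchanged pressure.

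The estimate \eqref{decay} is the principle of linearized stability \cite[Theorem 5.1.1]{Hen}. That principle states that an equilibrium of a semilinear parabolic equation with smooth nonlinearity attracts nearby solutions at the rate $e^{-\sigma t}$, provided the spectrum of the linearization lies in $\{\Re z<-\sigma\}$. We apply it in the base space $D(\mathbb A^{-1/4})$, where $\mathbb A$ is the Stokes operator. The bilinear term $\PP(v\cdot\nabla v')$ is continuous from $D(\mathbb A^{1/2})\times D(\mathbb A^{1/2})$ into this space, and $D(\mathbb A^{1/2})$ consists of the divergence-free fields in $H^1_0(\Omega)^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $q$ be the pressure of $v$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ near $K$ and be supported where $v$ is defined. The function $\nabla\cdot(\chi v)$ has zero integral and compact support in the connected open set $\Omega\setminus K$. It is therefore the divergence of some $v'\in C_c^\infty(\Omega\setminus K)^3$. The steady flow $\bar u=\chi v-v'$, with pressure $\chi q$, has its force in $C_c^\infty(\Omega\setminus K)^3$. Apply Theorem \ref{thma} with $\omega=\Omega\setminus K$.
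\end{proof}

\subsection{Discussion}

\begin{itemize}
\item
A cell $\delta^{-1}V((x-y)/\delta)$ has an $L^3$ norm independent of $\delta$. The constant $c$ in its transfer function is also independent of $\delta$. This is why the effect on the spectrum survives while the energy of the cell tends to zero. Theorem \ref{thmb} shows that some concentration at this critical scale is unavoidable.
\item
The stability obtained is local. The radius $r_0$ depends on $U$, and we give no lower bound for it as $\ep\to0$. Stabilization by a steady force with a large basin of attraction is left open.
\item
Dimension three is used twice. The flow $V_0$ in Lemma \ref{lem.osc} has three components, and the boundedness of $G_z^\flat$ relies on the decay $t^{-5/2}$ in \eqref{Ot}. We do not treat planar flows, nor steady controls acting through the boundary.
\end{itemize}

\section{Proof of Theorem \ref{thmb}}\label{sec.B}

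Let $\mathcal V$ be the space of divergence-free fields in $H^1_0(\Omega)^3$, and let $\mathcal V'$ be its dual. For $v,w\in\mathcal V$, the inequalities of H\"older and Sobolev give
\[
|\langle(L_u-L_{\bar u})v,w\rangle|\le2\|u-\bar u\|_{L^3}\|v\|_{L^6}\|\nabla w\|_{L^2}\lesssim\|u-\bar u\|_{L^3}\|v\|_{H^1}\|w\|_{H^1}.
\]
Take a circle $\Gamma$ in $\{\Re z>0\}$ which encloses an eigenvalue of $L_{\bar u}$ and does not meet its spectrum. By the Fredholm alternative, $z-L_{\bar u}:\mathcal V\to\mathcal V'$ is invertible for $z\in\Gamma$, and the inverses are uniformly bounded.

If $\|u-\bar u\|_{L^3}$ is small, a Neumann series shows that $z-L_u$ is also invertible on $\Gamma$, and that
\[
\Big\|\oint_\Gamma(z-L_u)^{-1}\dd z-\oint_\Gamma(z-L_{\bar u})^{-1}\dd z\Big\|_{\mathcal V'\to\mathcal V}\lesssim\|u-\bar u\|_{L^3}.
\]
The second integral is a nonzero multiple of a nonzero spectral projection. So the first integral is nonzero when $\|u-\bar u\|_{L^3}$ is small enough. Hence $\Gamma$ encloses an eigenvalue of $L_u$. \qed

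\end{document}
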